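\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\n{\mathfrak{n}}
\newcommand\s{\mathfrak{s}}
\newcommand\p{\mathfrak{p}}
\newcommand\z{\mathfrak{z}}
\newcommand\R{\mathbb{R}}
\newcommand\cP{\mathcal{P}}
\newcommand\cM{\mathcal{M}}
\newcommand\cL{\mathcal{L}}
\newcommand\la{\lambda}
\newcommand\id{\mathrm{id}}
\newcommand\ad{\mathrm{ad}}
\newcommand\ric{\mathrm{ric}}
\newcommand\Ric{\mathrm{Ric}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Ker{Ker}
\newcommand\<{\langle}
\renewcommand\>{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Einstein manifolds bi-Lipschitz to non-Einstein solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

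\begin{abstract}
A rank-one Einstein solvmanifold is determined by its nilradical, and only special nilpotent Lie algebras occur as such nilradicals. We show that this rigidity is lost when left-invariance is replaced by bi-Lipschitz equivalence to a left-invariant metric. If the nilradical has a large enough abelian factor, every nearby Lie group is bi-Lipschitz to a complete Einstein manifold. This includes groups whose nilradical is not an Einstein nilradical. We also prove that every complete simply connected manifold of dimension $m\ge5$ with sectional curvature in $[-1-\epsilon(m),-1]$ is bi-Lipschitz to a negatively curved Einstein manifold.
\end{abstract}

\section{Introduction}\label{s:intro}

The structure of homogeneous Einstein manifolds of negative scalar curvature is now known. By the solution of the Alekseevskii Conjecture \cite{BL}, each of them is a solvmanifold. Every Einstein solvmanifold is standard, as was shown for many nilradicals by Nikolayevsky \cite{N1} and in general by Lauret \cite{L2}. Heber \cite{H} reduced the standard ones to those of \emph{rank one}, in which the nilradical $\n$ has codimension one.

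The resulting picture is rigid. Following \cite{N1}, call a real semisimple derivation $\phi$ of $\n$ \emph{pre-Einstein} if $\Tr(\phi\psi)=\Tr\psi$ for all derivations $\psi$. It exists and is unique up to conjugation. A nonunimodular one-dimensional extension of $\n$ can be Einstein only if $\n$ is an \emph{Einstein nilradical}, that is, carries a nilsoliton metric, and the real part of the extending derivation is conjugate to a multiple of $\phi$ \cite{H,L1,N1}. Either condition can be destroyed by an arbitrarily small change of the Lie bracket.

\emph{Do these conditions obstruct an Einstein metric, or only its invariance?} All left-invariant metrics on a Lie group lie in one bi-Lipschitz class, so the precise question is whether that class can contain an Einstein metric when it contains no invariant one.

Inhomogeneous Einstein deformations of solvmanifolds were constructed in \cite{GL,Bi,AB,T}. They are asymptotic to solvmanifolds which are already Einstein. The theorems which perturb an almost Einstein metric of negative scalar curvature to an Einstein one \cite{M,Y,HJ,J} need the error to be small in an integral norm, or small in terms of the size of the manifold. Neither method applies to a left-invariant metric, whose error is the same at every point. Existence theorems in a bi-Lipschitz class, with no decay assumption, are known in K\"ahler geometry \cite{CY,WY}, where the equation is scalar. We prove such a theorem for the Riemannian Einstein equation.

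\bigskip

Let $\n$ be an Einstein nilradical, let $Q=\Tr\phi$, and let $\la_+$ be the largest eigenvalue of $\phi$. Let $S$ be the rank-one Einstein solvmanifold with the nilradical $\n$, scaled so that $\Ric=-Qg_S$, and let $\s$ be its Lie algebra. The curvature acts on symmetric two-tensors by an operator $\mathring R$, with the sign fixed by $\mathring Rg_S=\Ric$. Let $\varrho\ge0$ be the least number with $\mathring R\le\varrho$. We call $\n$ \emph{admissible} if $\n=\n_0\oplus\R^k$ for an Einstein nilradical $\n_0$ (possibly zero), and
\begin{equation}\label{eq:adm}
k\ge4,\qquad 8\varrho<Q^2-\la_+^2 .
\end{equation}

Roughly speaking, a manifold is \emph{$\eta$-modelled on $S$} if on every region of size $1/\eta$ it is $\eta$-close to $S$, together with the foliation of $S$ by the orbits of the nilradical (see Definition~\ref{d:mod}). This is a local condition, and it does not determine the quasi-isometry type. All our results follow from the next theorem.

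\begin{theorem}\label{th:main}
Let $\n$ be admissible. There is a constant $C$, and for every $\epsilon>0$ there is $\eta>0$, with the following property. Any manifold $(M,g_0)$ which is $\eta$-modelled on $S$ carries a complete metric $g$ such that
\[
\Ric(g)=-Qg,\qquad C^{-1}g_0\le g\le Cg_0 ,
\]
and whose curvature tensor at each point is $\epsilon$-close to that of $S$ in some orthonormal frame.
\end{theorem}

The metric we construct is of class $C^{3,\alpha}$. Being Einstein, it is analytic in harmonic coordinates.

\begin{theorem}\label{th:solv}
1. The abelian algebra $\R^n$ is admissible for $n\ge4$. For every Einstein nilradical $\n_0$, the algebra $\n_0\oplus\R^k$ is admissible for all large $k$.

2. Let $\n$ be admissible. For every Lie bracket on $\s$ close enough to the given one, the corresponding simply connected Lie group is bi-Lipschitz diffeomorphic to a complete Einstein manifold of bounded curvature.
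\end{theorem}

For example, let $n\ge4$ and let $D$ be a nonscalar diagonal matrix close to the identity. The group $\R^n\rtimes_D\R$ has no left-invariant Einstein metric, yet it is bi-Lipschitz to an Einstein manifold. The conformal dimension of its boundary is $\Tr D/\la_{\min}(D)$ \cite{P}. So simply connected Einstein manifolds with curvature arbitrarily close to $-1$ realize a whole interval of conformal dimensions.

The condition on the nilradical is not an obstruction either.

\begin{theorem}\label{th:2step}
Let $\n'$ be a nonsingular two-step nilpotent Lie algebra. For all large $k$, there is a simply connected solvable Lie group with the nilradical $\n'\oplus\R^k$ which is bi-Lipschitz diffeomorphic to a complete Einstein manifold.
\end{theorem}

By \cite[Example 3]{N1}, such an $\n'$ need not be an Einstein nilradical. In that case neither is $\n'\oplus\R^k$ \cite{N2}, so no solvable group with this nilradical has a left-invariant Einstein metric.

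When $S$ is the real hyperbolic space, we obtain a pinching theorem in which no group appears.

\begin{theorem}\label{th:pinch}
For every $m\ge5$ there are $\epsilon(m)>0$ and $C(m)$ such that any complete simply connected $m$-manifold with sectional curvature in $[-1-\epsilon(m),-1]$ is $C(m)$-bi-Lipschitz diffeomorphic to a complete Einstein manifold of pinched negative curvature.
\end{theorem}

This is false for $m=3$, since $\R^2\rtimes_{\mathrm{diag}(1,1+\epsilon)}\R$ is not quasi-isometric to a space form. We do not know whether it holds for $m=4$.

The difficulty in Theorem~\ref{th:main} comes from the noncompact family $\cP$ of left-invariant Einstein metrics on $S$. As one moves from one orbit of the nilradical to the next, a small error in the equation makes the metric drift along $\cP$, and the drift accumulates. We cancel it by inserting exact Einstein ``waves'' of small amplitude $\delta$ at infinitely many scales. To the first order in $\delta$, a wave moves the metric along a large sphere in $\cP$. To the second order, the nonlinearity of the Einstein equation moves it inwards.

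The use of oscillations for their quadratic effect goes back to Nash \cite{Na}. Hartnoll and Santos \cite{HS} found, by perturbative and numerical methods, that a scalar field oscillating at all scales changes the scaling exponents of anti-de Sitter space. We also use the DeTurck gauge \cite{D} and the weighted maximum principle of Graham and Lee \cite{GL}.

Section~\ref{s:prelim} fixes the notation. Section~\ref{s:lin} solves the linearized equation up to a slowly varying remainder, and Section~\ref{s:waves} constructs the waves. Theorem~\ref{th:main} is proved in Section~\ref{s:proof}, and the other three theorems in Section~\ref{s:appl}.

\section{Preliminaries}\label{s:prelim}

Until Section~\ref{s:appl}, $\n$ is an admissible algebra of dimension $n$, and $N$ is its simply connected group.

\subsection{The model}

We have $Q=\Tr\phi=\Tr\phi^2$. By \cite{H,L1}, $\s=\R e_0\oplus\n$, where $e_0$ is a unit vector orthogonal to $\n$ and $[e_0,X]=-\phi X$ for $X\in\n$. The derivation $\phi$ is symmetric and positive, and $\ric_\n=Q(\phi-\id)$. Let $e_1,\dots,e_n$ be an orthonormal basis of $\n$ with $\phi e_i=\la_ie_i$, and let $\la_-=\min\la_i$. Identify $S$ with $\R\times N$ by $(r,x)\mapsto x\exp(re_0)$. As left-invariant vector fields,
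\[
e_0=\partial_r,\qquad e_i=e^{-\la_ir}X_i,
\]
where the $X_i$ are left-invariant on $N$. We call $e_1,\dots,e_n$ \emph{horizontal}. The Laplacian on functions is $\Delta=\partial_r^2+Q\partial_r+\sum_{i\ge1}e_i^2$.

A tensor on $S$ is identified with its components in this frame, and $e_0,e_i,X_i,\Delta$ act componentwise. The spaces $C^{l,\alpha}$ are the uniform H\"older spaces of $S$, with $\alpha\in(0,1)$ fixed. For an inner product $P$ and a $P$-symmetric endomorphism $A$, we write $PA$ for $P(A\cdot,\cdot)$. We fix a smooth function $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

Let $\p$ be the space of symmetric derivations of $\n$ commuting with $\phi$, extended by zero to $\s$, and let $\p_0$ consist of the traceless ones. As $\phi$ is pre-Einstein, the sum $\p=\p_0\oplus\R\phi$ is orthogonal. Since $\p$ is a Lie triple system,
\[
\cP=\{g_Se^{2A}\mid A\in\p\}
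\]
is a closed totally geodesic submanifold of the space of inner products on $\s$. Each $P=g_Se^{2A}$ is the pull-back of $g_S$ by the automorphism $e^A$. So $P$ is Einstein, and every object attached to $g_S$ has a counterpart for $P$, such as $\p_0(P)=e^{-A}\p_0e^A$. If $a\in\p_0(P)$, then $Pe^{2a}\in\cP$.

Write $A=\Lambda+\tau\phi$, with $\Lambda=\Lambda(P)\in\p_0$ and $\tau=\tau(P)\in\R$, and put $U(P)=\Tr\Lambda^2$. Then $\Lambda\in\p_0(P)$, and
\begin{equation}\label{eq:dU}
\tfrac{d}{dt}\big|_{t=0}\,U(Pe^{2ta})=2\Tr(\Lambda a)\qquad\text{for }a\in\p_0(P).
\end{equation}
If in addition $a$ commutes with $\Lambda$, then $U(Pe^{2a})=\Tr(\Lambda+a)^2$.

Let $\z$ be the intersection of the center of $\n$ with $[\n,\n]^\perp$. It contains $\R^k$, so $\dim\z\ge4$. It is $\p$-invariant, hence $P$-orthogonal to $[\n,\n]$ for every $P\in\cP$. Every endomorphism of $\z$ extends by zero to a derivation, so $\phi=\id$ on $\z$.

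\subsection{The Einstein equation}

For a metric $\hat g$ and a small symmetric tensor $h$, put $g=\hat g+h$ and
\[
\Phi(\hat g,h)=2(\Ric(g)+Qg)-\cL_Wg,\qquad W=\Tr_g(\nabla^g-\nabla^{\hat g}).
\]
If $\Phi(\hat g,h)=0$, the Bianchi identity gives $\nabla^*\nabla W=\Ric(W)$. Suppose also that $g$ is complete, has bounded curvature and $\Ric(g)\le-g$, and that $W$ is bounded. Then $W=0$ by the Omori--Yau maximum principle, and $g$ is Einstein. These conditions will hold whenever we solve $\Phi=0$ on the whole manifold.

The derivative of $\Phi(g_S,\cdot)$ at zero is $L=\nabla^*\nabla-2\mathring R$. On components, $\nabla_{e_0}=e_0$ and $\nabla_{e_i}=e_i+\Gamma_i$, with constant skew-symmetric operators $\Gamma_i$. Hence
\begin{equation}\label{eq:L}
L=L_0+\sum\nolimits_{i\ge1}e_iB_i,\qquad L_0=-\Delta+\cM,
\end{equation}
where $B_i=-2\Gamma_i$, and $\cM=-\sum\Gamma_i^2-2\mathring R$ is a constant symmetric operator. The next lemma is a gauge-fixed form of the second variation formula of \cite{H}.

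\begin{lemma}\label{l:M}
$\cM\ge0$ and $\Ker\cM=g_S\p_0$. A tensor which depends only on $r$ and takes values in $\Ker\cM$ has zero trace and zero divergence.
\end{lemma}

\begin{proof}
Let $h=g_SA$ be constant, so that $Lh=\cM h$. Let $a_i$ be the eigenvalues of $A$, and let $c_{ij}^k$ be the structure constants of $\s$ in an orthonormal eigenbasis. Let $B$ be the Killing operator. Define $H,Y\in\s$ by $\<H,X\>=\Tr\ad_X$ and $\<Y,X\>=\Tr(A\,\ad_X)$. By \cite[7.38]{Be},
\[
\Tr(\ric\,A)=\tfrac14\sum(a_k-a_i-a_j)(c_{ij}^k)^2-\tfrac12\Tr(BA)-\Tr(A\,\ad_H).
\]
For the metric $g_Se^{tA}$, the data $c_{ij}^k$, $B$, $H$ become $e^{t(a_k-a_i-a_j)/2}c_{ij}^k$, $e^{-tA}B$, $e^{-tA}H$. So the derivative of $\Tr(\ric\,A)$ at $t=0$ is
\[
\tfrac14\sum(a_k-a_i-a_j)^2(c_{ij}^k)^2+\tfrac12\Tr(BA^2)+\<Y,AH\>.
\]
The derivative of $W$ is $W'=\operatorname{div}h=Y-AH$, and $\<\cL_{W'}g_S,h\>=-2\<Y,W'\>$. Therefore
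\[
\<\cM h,h\>=\tfrac12\sum(a_k-a_i-a_j)^2(c_{ij}^k)^2+\Tr(BA^2)+2|Y|^2 .
\]
Here $\Tr(BA^2)=Q|Ae_0|^2$, so all three terms are nonnegative. The first two vanish exactly when $A$ is a derivation of $\s$ with $Ae_0=0$, that is, when $A\in\p$. In that case $Y\perp\n$ and $\<Y,e_0\>=-\Tr(A\phi)=-\Tr A$. This identifies the kernel. For $A\in\p_0$ we have $Y=AH=Ae_0=0$, which gives the last assertion.
\end{proof}

Let $\Pi$ be the orthogonal projection to $\Ker\cM$. We write $L_P,\cM_P,\Pi_P$ for the counterparts of these operators for $P\in\cP$.

\subsection{Manifolds modelled on $S$}

Let $K$ be the group of orthogonal automorphisms of $\s$ fixing $e_0$. It preserves $\cP$, $U$ and $\tau$. Let $N_t$ be the ball of radius $t$ about the identity in $N$.

\begin{definition}\label{d:mod}
Let $M=\R\times\Sigma$, with $\dim\Sigma=n$. Suppose $M$ has a $K$-structure whose frames consist of $\partial_r$ and $n$ vectors tangent to $\Sigma$, and a $K$-connection $\nabla^0$. Let $g_0$ be the metric in which these frames are orthonormal. We say that $(M,g_0)$ is \emph{$\eta$-modelled on $S$} if every point $(r_0,x_0)$ is the center of a chart
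\[
[-1/\eta,1/\eta]\times N_{1/\eta}\to M,\qquad(t,x)\mapsto(r_0+t,F(x)),
\]
in which some section of the $K$-structure is $\eta$-close to $(e_0,\dots,e_n)$ and has an $\eta$-small connection form, both in the $C^{10}$-norm of $S$.
\end{definition}

Such an $M$ is complete. As $\cP$ is $K$-invariant, it makes sense to speak of a metric on $M$ \emph{with values in $\cP$}.

\section{The linearized equation}\label{s:lin}

We use a standard consequence of the maximum principle and the Schauder estimates (compare \cite{GL}). Let $\nabla$ be a left-invariant metric connection on a Euclidean vector bundle over $S$, let $c\in\R$, and let $V$ be a constant positive definite operator. Then $\nabla^*\nabla+c\nabla_{e_0}+V$ is an isomorphism from $C^{l+2,\alpha}$ to $C^{l,\alpha}$.

Put $C^l_s=e^{-sr}C^{l,\alpha}$. Since $\Delta e^{-sr}=-s(Q-s)e^{-sr}$, the following maps from $C^{l+2}_s$ to $C^l_s$ are isomorphisms:
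\[
L_0\ \text{ for }0<s<Q,\qquad L_0+\Pi\ \text{ for }s=0,\qquad L\ \text{ for }s_-<s<s_+ .
\]
Here $s_\pm$ are the roots of $s(Q-s)=2\varrho$. By \eqref{eq:adm}, $s_+-s_->\la_+$.

\begin{lemma}\label{l:weights}
1. If $0<s<s_+$, the equation $Lw=f$ has a solution $w\in C^{l+2}_s$ for every $f\in C^l_s$.

2. If $0\le s\le s_-$ and $i\ge1$, the equation $Lw=e_iF$ has a solution $w\in C^{l+2}_s$ for every $F\in C^{l+1}_s$.

The solutions are given by bounded linear operators which do not depend on $l$ and commute with the left translations by $N$.
\end{lemma}

\begin{proof}
Suppose assertion 1 holds for all the weights $s+\la_j$. We deduce assertion 2 for $s$. The field $X_i=e^{\la_ir}e_i$ commutes with $\partial_r$. For $j\ge1$, the bracket $[e_j,e_i]$ is a combination of fields with eigenvalues greater than $\la_i$. So by \eqref{eq:L},
\[
[L,X_i]=\sum\nolimits_{\la_j>\la_i}e_j\,e^{\la_ir}B_{ij},
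\]
where the $B_{ij}$ are left-invariant operators of order at most one. Solve $Lv=e^{-\la_ir}F$ with $v\in C^{l+3}_{s+\la_i}$. Then $X_iv\in C^{l+2}_s$, and
\[
L(X_iv)=e_iF+\sum\nolimits_{\la_j>\la_i}e_jF_j,\qquad F_j=e^{\la_ir}B_{ij}v\in C^{l+1}_s .
\]
Assertion 2 follows by descending induction on $\la_i$.

For $s>0$, assertion 2 implies assertion 1 with the same weight, because $v=L_0^{-1}f$ satisfies $Lv=f+\sum e_iB_iv$.

Assertion 1 is known on $(s_-,s_+)$, and $s+\la_+<s_+$ whenever $s\le s_-$. The two implications therefore lower the left end of the interval of weights by $\la_-$ at a time, until they reach $s=0$.
\end{proof}

For bounded tensors we can solve the equation up to a remainder which lies in $\Ker\cM$ and varies slowly in the horizontal directions.

\begin{proposition}\label{p:lin}
For every $\nu\in(0,1)$ there are linear operators $G$ and $A$, bounded from $C^{l,\alpha}$ to $C^{l+2,\alpha}$ for all $l$, such that $LG+A=\id$, $\Pi A=A$, and
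\[
\|Af\|_{l+2,\alpha}\le C\|f\|_{l,\alpha},\qquad\|e_iAf\|_{l+2,\alpha}\le C\nu\|f\|_{l,\alpha}\quad(i\ge1),
\]
with $C$ independent of $\nu$.
\end{proposition}

\begin{proof}
Define $t$ by $e^{-\la_-t}=\nu$, and regard $e^{t\phi}$ as an automorphism of $N$. For $\beta\in C_c^\infty(N)$ and $z\in S$, let
\[
(J_\beta v)(z)=\int_Nv(z\cdot e^{t\phi}y)\,\beta(y)\,dy .
\]
Changing variables gives $e_iJ_\beta=e^{-\la_it}J_{\beta_i}$ for $i\ge1$, and $e_0J_\beta=J_\beta e_0+J_{\beta_0}$, with functions $\beta_i\in C_c^\infty(N)$ independent of $t$. The same substitutions apply to difference quotients. So on each H\"older space, $J_\beta$ has norm at most $C$ and $e_iJ_\beta$ has norm at most $C\nu$.

Fix $\beta$ with $\int\beta=1$. For $Y\in\n$,
\[
v(z)-v(z\exp Y)=-Y\int_0^1v(z\exp t'Y)\,dt',
\]
where $Y$ differentiates in $z$. Averaging over $Y$ gives $v-J_\beta v=\sum_{i\ge1}e_iF_iv$, with operators $F_i$ bounded on each H\"older space.

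Given $f$, let $v=(L_0+\Pi)^{-1}f$ and $Af=\Pi J_\beta v$. Then
\[
Lv=f-\Pi v+\sum e_iB_iv=f-Af+\sum e_i(B_iv-\Pi F_iv).
\]
By assertion 2 of Lemma~\ref{l:weights} with $s=0$, the last sum equals $Lw$ for some $w\in C^{l+2,\alpha}$. Put $Gf=v-w$.
\end{proof}

\section{Einstein waves}\label{s:waves}

Let $\xi\in\n^*$ be nonzero, vanish on $[\n,\n]$, and satisfy $\xi\circ\phi=\la\xi$. Let $\theta:N\to\R$ be the homomorphism with differential $\xi$. Fix $P_0\in\cP$, and let $\psi(r)>0$ be the bounded solution of
\[
\psi''+Q\psi'=|\xi|^2_{P_0}e^{-2\la r}\psi,\qquad\psi(+\infty)=1 .
\]
It is a multiple of $z^{Q/2\la}K_{Q/2\la}(z)$, where $z=|\xi|_{P_0}e^{-\la r}/\la$ and $K_{Q/2\la}$ is the modified Bessel function. With all its derivatives, $\psi$ converges exponentially at $+\infty$ and decays faster than any exponential at $-\infty$. The function $\omega=\psi(r)\cos\theta$ is harmonic for $P_0$.

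Fix $s\in(0,\la_-/2)$ less than the absolute values of all nonzero roots of $t^2+Qt=\mu$, for all eigenvalues $\mu$ of $\cM$. Let $E^l$ be the space of symmetric tensors $h$ which depend only on $r$ and $\theta\bmod2\pi$, and for which $\cosh(sr)\,h\in C^{l,\alpha}$.

\begin{lemma}\label{l:wave}
1. For $P\in\cP$ near $P_0$ and small $a\in\p_0(P)$, there are $q(P,a)\in\p_0(P)$ and $h(P,a)\in E^{10}$, smooth in $(P,a)$ and vanishing for $a=0$, such that the metric
\[
\mathsf w(P,a;r,\theta)=P\exp\bigl(2\omega a+2\zeta(r)q\bigr)+h
\]
satisfies $\Ric=-Q\mathsf w$. Moreover, $q=q_2(P,a)+O(|a|^3)$, where $q_2$ is quadratic in $a$.

2. Let $a\in\p_0(P_0)$ vanish on the $P_0$-orthogonal complement of $V=\z\cap\Ker\xi$. Let $\Lambda\in\p_0(P_0)$ satisfy $\xi\circ\Lambda=\mu\xi$. Then
\[
\Tr\bigl(\Lambda\,q_2(P_0,a)\bigr)=-c_\la\,\mu\Tr a^2,
\]
where $c_\la>0$ depends only on $\la$ and $Q$.
\end{lemma}

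\begin{proof}
After an automorphism we can assume that $P_0=g_S$.

1. The metric $\hat g=P\exp(2\omega a+2\zeta q)$ takes values in $\cP$, and the derivatives of its components lie in every $E^l$. In the left-invariant frame, $\Phi$ is a smooth function of the two-jets of $\hat g$ and $h$. It vanishes when $\hat g$ is a constant element of $\cP$ and $h=0$. So $(P,a,q,h)\mapsto\Phi(\hat g,h)$ is a smooth map to $E^8$. By Lemma~\ref{l:M}, its derivative in $(q,h)$ at $(g_S,0,0,0)$ is
\[
(q,h)\mapsto L(2\zeta g_Sq+h).
\]

We construct a bounded right inverse. Split $f\in E^8$ into its mean $\bar f(r)$ over $\theta$ and the remainder $f_1$. For $\bar f$ the equation is $-v''-Qv'+\cM v=\bar f$. On $(\Ker\cM)^\perp$ it has a solution in $E^{10}$, by the choice of $s$. On $\Ker\cM$, the solution which decays at $-\infty$ has a limit $2g_Sq$ at $+\infty$, and differs from $2\zeta g_Sq$ by an element of $E^{10}$.

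For $f_1$, Lemma~\ref{l:weights} gives a solution $v\in C^{10}_s$. By equivariance, it depends only on $r$ and $\theta\bmod2\pi$. Subtracting its mean, we can assume that the mean is zero. Since $e_iv=\xi(e_i)e^{-\la r}\partial_\theta v$, we get $|v|\le2\pi\sup_\theta|\partial_\theta v|\le Ce^{(\la-s)r}$. As $\la>2s$, the Schauder estimates give $v\in E^{10}$.

The implicit function theorem now yields $q$ and $h$ with $\Phi(\hat g,h)=0$, so $\mathsf w$ is Einstein. For all $q\in\p_0(P)$ and $h\in E^{10}$ we have
\begin{equation}\label{eq:mean}
\int_\R\Pi_P\,\overline{L_P(2\zeta Pq+h)}\,dr=-2QPq ,
\end{equation}
where the bar is the mean over $\theta$. The derivative of $\Phi$ in $a$ at $(P,0,0,0)$ has mean zero. So by \eqref{eq:mean}, $q$ has no linear term in $a$.

2. The subspace $V$ is central and orthogonal to $[\n,\n]$, and $\phi=\id$ on it. So $S$ is a warped product $S'\times V$, with $g_S=g'+e^{2r}\sum dy_i^2$, and $\omega$ is a function on $S'$. Choose the coordinates $y_i$ so that $a$ is diagonal, with eigenvalues $a_i$. Then
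\[
g_Se^{2\omega a}=g'+\sum e^{2b_i}dy_i^2,\qquad b_i=r+a_i\omega .
\]
Let $b=\sum b_i$. The Ricci tensor of this metric equals $\Ric(g')-\nabla db-\sum db_i^2$ on $S'$, equals $-\Delta_{g'}b_i-\<db_i,db\>$ on the unit vector along $y_i$, and has no mixed terms. As $\Tr a=0$, the function $b$ does not depend on $a$. As $\omega$ is harmonic on $S$, we obtain
\[
(\Ric+Q)(g_Se^{2\omega a})=-(\Tr a^2)\,d\omega^2 .
\]
Hence $q$ and $h$ are of the second order along the line $\R a$, and their quadratic terms satisfy $L(2\zeta g_Sq_2+h_2)=2(\Tr a^2)\,d\omega^2$. Apply \eqref{eq:mean} and pair with $g_S\Lambda$. Since $\Lambda e_0=0$, this gives the claim with
\[
c_\la=\frac1{2Q}\int_\R\psi^2|\xi|^2e^{-2\la r}dr .
\]
A shift of $r$ shows that $c_\la$ does not depend on $|\xi|$.
\end{proof}

We call $\mathsf w$ a \emph{wave}. Its components tend to $P$ as $r\to-\infty$, and to
\[
P^+(P,a,\theta)=P\exp\bigl(2a\cos\theta+2q(P,a)\bigr)\in\cP
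\]
as $r\to+\infty$. The next proposition shows that finitely many waves suffice to push a large sphere in $\cP$ inwards, \emph{for every value of the phase $\theta$}.

\begin{proposition}\label{p:waves}
There are $R>1$, finitely many waves $\mathsf w_i$ defined for $P$ in open sets $\mathcal O_i\subset\cP$, and smooth fields $a_i(P)\in\p_0(P)$ with compact support in $\mathcal O_i$, such that
\begin{equation}\label{eq:decrease}
U\bigl(P_i^+(P,\delta a_i(P),\theta)\bigr)\le U(P)-\delta^2\Tr a_i(P)^2+C\delta^3
\end{equation}
for all $P$, all $\theta$ and all small $\delta\ge0$, and such that $\sum_i\Tr a_i^2\ge1$ on the set
\[
\mathcal K=\{P\in\cP\mid R-1\le\sqrt{U(P)}\le R,\ |\tau(P)|\le1\}.
\]
\end{proposition}

\begin{proof}
Let $P_0\in\mathcal K$ and $\Lambda=\Lambda(P_0)$. As $\Lambda$ is traceless, its largest eigenvalue is at least $(R-1)/n$. As it is a derivation, each of its eigenvalues on $\n$ is a sum of at most $n$ of its eigenvalues on $\n/[\n,\n]$. So there is a covector $\xi$ as above with $\xi\circ\Lambda=\mu\xi$ and $\mu\ge(R-1)/n^2$. Take the wave defined by $P_0$ and $\xi$.

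The space $V=\z\cap\Ker\xi$ is $\Lambda$-invariant, and $\dim V\ge3$. So there is a $P_0$-symmetric endomorphism $a$ of $V$, commuting with $\Lambda$, such that
\begin{equation}\label{eq:a}
\Tr a=0,\qquad\Tr(\Lambda a)=0,\qquad\Tr a^2=1 .
\end{equation}
Extended by zero, $a$ lies in $\p_0(P_0)$. Since $\Lambda(P)$ is a nonzero element of $\p_0(P)$, we can extend $a$ to a smooth field $a(P)\in\p_0(P)$ which satisfies \eqref{eq:a}, with $\Lambda=\Lambda(P)$, for $P$ near $P_0$. By \eqref{eq:dU} and Lemma~\ref{l:wave},
\[
U\bigl(P^+(P,\delta a(P),\theta)\bigr)=U(P)+\delta^2\kappa(P,\theta)+O(\delta^3),
\]
where $\kappa$ is continuous and $\kappa(P_0,\theta)=\cos^2\theta-2c_\la\mu$.

There are finitely many $\la$, so we can fix $R$, independently of $P_0$, such that $\kappa(P_0,\cdot)\le-2$. Then $\kappa\le-1$ near $P_0$. Multiply $a(P)$ by a bump function supported in that neighborhood and equal to $1$ near $P_0$. This only rescales $\delta$, so \eqref{eq:decrease} holds. The claim follows from the compactness of $\mathcal K$.
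\end{proof}

\begin{remark}
The inequality $\dim\z\ge4$ is needed only to solve \eqref{eq:a}. This is the step which fails for the hyperbolic space of dimension four.
\end{remark}

\section{Proof of Theorem~\ref{th:main}}\label{s:proof}

Fix the data of Proposition~\ref{p:waves}. Constants denoted by $C$, or implied by $O(\cdot)$, depend only on $S$ and on these data. We choose, in this order, a small $\nu$, a large $\ell$, a small $\delta$ and a small $\eta$, and we put
\[
T=\delta^{-1/2},\qquad\rho=\delta^3 .
\]
Thus $e^{-sT}$ and $\delta T\rho$ are less than $\nu\rho$, while $T\rho=\delta^{5/2}$ is much less than $\delta^2$.

We use the charts of Definition~\ref{d:mod} only on regions whose size is bounded in terms of $T$. There, a computation on $M$ differs from the same computation on $S$ by an error which tends to zero with $\eta$. As $\eta$ is chosen last, these errors are less than $\rho^2$, and we omit them.

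For a tensor $v$ on $M$, let $\|v\|$ be its $C^{3,\alpha}$-norm and $|v|$ its $C^{1,\alpha}$-norm. Let $[v]$ be the $C^{3,\alpha}$-norm of its horizontal $\nabla^0$-derivative. Errors in metrics are measured by $\|\cdot\|$, and errors in the equation by $|\cdot|$. Tensors on one vertical line $\R\times\{x\}$ are compared by $\nabla^0$-parallel transport. Since $e_i=e^{-\la_ir}X_i$,
\begin{equation}\label{eq:shift}
\|v(r-t)\|\le C\|v\|,\qquad[v(r-t)]\le Ce^{-\la_-t}[v]\qquad(0\le t\le3T).
\end{equation}

Let $C_0$ be the constant in \eqref{eq:GA} below, and define two sets of symmetric tensors on $M$:
\[
\mathfrak U=\{u\mid\|u\|\le C_0\rho,\ [u]\le C_0\nu\rho\},\qquad\mathfrak F=\{f\mid|f|\le\rho\}.
\]
For each $u\in\mathfrak U$ we build a metric $\hat g$, uniformly equivalent to $g_0$, whose error in the Einstein equation is essentially $\Pi u$. We then choose $u$ to cancel the remainder of Proposition~\ref{p:lin}.

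\subsection{The approximate solution}

Fix $u\in\mathfrak U$. Put $\tilde u=\zeta(r-1)u$ and $p(r)=-\int_0^Te^{-Qt}\tilde u(r-t)\,dt$. Then
\begin{equation}\label{eq:p}
\|p\|\le C\rho,\qquad[p]\le C\nu\rho,\qquad p'+Qp=-\tilde u+O(e^{-QT}).
\end{equation}

For $j\ge0$ let $b_j=2Tj$ and $c_j=b_j+T$. The $j$th \emph{slab} is the region $b_j\le r\le b_{j+1}+1$. We group consecutive slabs into \emph{cycles} of a fixed length, as follows.

For the cycle which starts at the level $b$, choose a maximal $1$-separated set in $\{b-T\}\times\Sigma$, and a chart centered at each of its points. Color the points so that any two of the same color are more than $10$ apart. A fixed number of colors, depending only on $S$, is enough. The cycle has one slab for each pair (color, $i$), where $i$ numbers the waves, and one last slab. Fix a smooth $\chi:N\to[0,1]$ supported in $N_3$ and equal to $1$ on $N_2$. In each chart, regard $\chi$ as a function independent of $r$. On the slabs of the cycle, $[\chi]\le Ce^{-\la_-T}$.

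We define inductively metrics $\sigma_j$ with values in $\cP$, parallel along the vertical lines, starting from $\sigma_0=g_0$. Given $\sigma_j$, define a metric $w_j$ on the $j$th slab.

\begin{enumerate}
\item[(a)] Suppose the slab corresponds to a pair (color, $i$). In each chart of that color, put
\[
w_j=\mathsf w_i\bigl(\sigma_j,\ \delta\chi a_i(\sigma_j);\ r-c_j,\ \theta_i(e^{(c_j-b+T)\phi}x)\bigr).
\]
Put $w_j=\sigma_j$ outside the supports of the fields $\chi a_i(\sigma_j)$. The last two arguments represent a left translation of $S$ which moves the wave to the level $c_j$.

\item[(b)] Suppose the slab is the last one of its cycle. With $\tau=\tau(\sigma_j)$, put
\[
w_j=\bigl(1-\tau\zeta'(r-c_j)\bigr)^2dr^2+\bigl(\sigma_je^{-2\tau\zeta(r-c_j)\phi}\bigr)\big|_\n .
\]
For constant $\sigma_j$, this is the pull-back of $\sigma_j$ by $r\mapsto r-\tau\zeta(r-c_j)$.
\end{enumerate}

In both cases, $w_j$ is an exact Einstein metric on $S$ if $\sigma_j$ and $\chi$ are replaced by constants. Let $\sigma_j^+$ be the limit of the formula for $w_j$ as $r\to+\infty$. It is given by $P_i^+$ in case (a), and it equals $\sigma_je^{-2\tau\phi}$ in case (b). Now set
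\[
d_j=\Pi_{\sigma_j}\int_{b_j}^rp(t)\,dt,\qquad\hat g_j=w_j+d_j .
\]
Finally, let $\sigma_{j+1}$ be the point of $\cP$ nearest to the value of $\hat g_j$ at the level $b_{j+1}$, in the Euclidean space $S^2\s^*$.

\begin{lemma}\label{l:bounded}
The construction can be continued for all $j$. We have $[\sigma_j]\le C\nu\rho$ on the $j$th slab, and $U(\sigma_j)\le R^2$, $|\tau(\sigma_j)|\le\delta$ at the start of every cycle. Moreover, $\hat g_j=\sigma_j+O(\delta)$, and $\hat g_{j+1}=\hat g_j+O(\nu\rho)$ where two slabs overlap.
\end{lemma}

\begin{proof}
We argue by induction. Suppose the bounds on $U$ and $\tau$ hold at the start of the current cycle, and $[\sigma_j]\le\rho$. The estimates below show that each slab changes $\sigma_j$ by $O(\delta)$. As a cycle has a fixed number of slabs, $\sigma_j$ lies in a fixed compact subset of $\cP$, and $\tau(\sigma_j)=O(\delta)$. So $w_j=\sigma_j+O(\delta)$. By \eqref{eq:shift} and \eqref{eq:p},
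\begin{equation}\label{eq:d}
\|d_j\|\le CT\rho,\qquad[d_j]\le C\nu\rho\int_0^\infty e^{-\la_-t}dt+CT\rho\,[\sigma_j]\le C\nu\rho .
\end{equation}

Consider the overlap $b_{j+1}\le r\le b_{j+1}+1$. There $w_j=\sigma_j^++O(e^{-sT})$. The horizontal derivatives of $\sigma_j$, of $\chi$ and of the phase are $O(e^{-sT})$, so $[w_j]=O(e^{-sT})$. With \eqref{eq:d} this gives $[\sigma_{j+1}]\le C\nu\rho\le\rho$.

The tensor $d_j$ is tangent to $\cP$ at $\sigma_j$, and $\sigma_j^+=\sigma_j+O(\delta)$. Hence
\begin{equation}\label{eq:next}
\sigma_{j+1}=\sigma_j^++d_j(b_{j+1})+O(\delta T\rho).
\end{equation}
On the overlap we also have $w_{j+1}=\sigma_{j+1}+O(e^{-sT})$ and $d_{j+1}=d_j-d_j(b_{j+1})+O(\delta\rho)$. These relations give $\hat g_{j+1}-\hat g_j=O(\nu\rho)$.

It remains to recover the bounds on $U$ and $\tau$ at the end of the cycle. Fix a vertical line, and let $P$ be the value of $\sigma_j$ on it at the start of the cycle. By \eqref{eq:next}, each slab replaces $\sigma_j$ by $\sigma_j^++O(\delta^{5/2})$. The last slab thus makes $\tau=O(\delta^{5/2})$ and changes $U$ by $O(\delta^{5/2})$.

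If $\sqrt{U(P)}<R-1$, the bound on $U$ is clear. Otherwise $P\in\mathcal K$. The line passes through the set $\chi=1$ of some chart, and every wave is applied once in that chart. Apply \eqref{eq:decrease} to all the slabs of type (a), with $\delta\chi$ in place of $\delta$. With $P$ written in the frame of that chart, the total change of $U$ is at most
\[
-\delta^2\sum\nolimits_i\Tr a_i(P)^2+C\delta^{5/2}\le-\delta^2+C\delta^{5/2}<0 .\qedhere
\]
\end{proof}

Put $\hat g_{-1}=\sigma_{-1}=g_0$ on $r\le1$. Since $d_0=0$ for $r\le1$, the overlap estimate also holds for $j=-1$. Join the $\hat g_j$ into a metric $\hat g$ on $M$, interpolating on each overlap with $\zeta(r-b_{j+1})$. Join the projections $\Pi_{\sigma_j}$ in the same way into an operator $\hat\Pi$.

\begin{lemma}\label{l:error}
$|\Phi(\hat g,0)-\hat\Pi\tilde u|\le C\nu\rho$.
\end{lemma}

\begin{proof}
By the overlap estimate, it is enough to consider $\hat g_j$ on a unit ball about a point $z$ of the $j$th slab. Let $P=\sigma_j(z)$. Let $w^0$ be obtained from $w_j$ by freezing $\sigma_j$ and $\chi$ at $z$, and let $d^0(r)$ be the restriction of $d_j$ to the vertical line through $z$. The bounds on $[\sigma_j]$, $[\chi]$ and $[d_j]$ give $\hat g_j=w^0+d^0+O(\nu\rho)$.

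The metric $w^0$ is Einstein and equals $P+O(\delta)$. The tensor $d^0$ is $O(T\rho)$ and takes values in $\Ker\cM_P$, so it has zero trace and divergence for $P$ by Lemma~\ref{l:M}. Therefore
\[
\Phi(w^0+d^0,0)=L_Pd^0+O(\delta T\rho)=-\Pi_P(p'+Qp)+O(\nu\rho).
\]
The claim follows from \eqref{eq:p}.
\end{proof}

\subsection{The correction}

We transfer Proposition~\ref{p:lin} to $M$ by a slowly varying partition of unity. For each integer $i$, choose a maximal $1$-separated set at the level $(i-2)\ell$. Take a partition of unity on $\Sigma$ with bounded derivatives at that level, subordinate to the balls of radius $3$ about its points. Multiply its members by $\zeta(r/\ell-i+1)-\zeta(r/\ell-i)$.

Together, the resulting functions $\chi_\gamma$ sum to one on $M$. Their supports have multiplicity at most $C$, and each lies in one chart. Each support lies at least $\ell$ above the level where the function was chosen. So the derivatives of $\chi_\gamma$ of orders $1$ to $6$ are $O(1/\ell)$.

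Choose cutoff functions $\chi'_\gamma$ with bounded derivatives, equal to $1$ on the support of $\chi_\gamma$ and supported in its unit neighborhood. Let $P_\gamma\in\cP$ be the value of the relevant $\sigma_j$ at a fixed point of that support. As $\ell$ is chosen before $\delta$, we have $\hat g=P_\gamma+O(\delta)$ on the support of $\chi'_\gamma$. Let $G_\gamma,A_\gamma$ be the operators of Proposition~\ref{p:lin} for the metric $P_\gamma$. Using the charts, define
\[
\mathsf Gf=\sum\nolimits_\gamma\chi_\gamma G_\gamma(\chi'_\gamma f),\qquad
\mathsf Af=\sum\nolimits_\gamma\chi_\gamma A_\gamma(\chi'_\gamma f).
\]
For $\ell\ge1/\nu$ we have
\begin{equation}\label{eq:GA}
\|\mathsf Gf\|\le C_\nu|f|,\qquad\|\mathsf Af\|\le C_0|f|,\qquad[\mathsf Af]\le C_0\nu|f| .
\end{equation}
Here $C_\nu$ depends on $\nu$. The constant $C_0$ depends only on $S$ and $R$, because every $P_\gamma$ satisfies $\sqrt U\le R+1$ and $|\tau|\le1$.

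Let $f\in\mathfrak F$. On the support of $\chi_\gamma$, the derivative of $\Phi(\hat g,\cdot)$ at zero differs from $L_{P_\gamma}$ by $O(\delta)$. The commutator $[L_{P_\gamma},\chi_\gamma]$ is $O(1/\ell)$. The nonlinear terms are $O(\|\mathsf Gf\|^2)$. So, after increasing $C_\nu$,
\[
|\Phi(\hat g,\mathsf Gf)-\Phi(\hat g,0)-f+\mathsf Af|\le C_\nu(1/\ell+\delta)\rho .
\]
Also $\mathsf Af=\hat\Pi\mathsf Af+O(\delta\rho)$. Define
\[
\Psi(u,f)=\Phi(\hat g,\mathsf Gf)+\hat\Pi(\mathsf Af-\tilde u),
\]
where $\hat g,\hat\Pi,\mathsf G,\mathsf A$ are all constructed from $u$. By Lemma~\ref{l:error} and the order in which the parameters were chosen,
\[
|\Psi(u,f)-f|\le\bigl(C\nu+C_\nu(1/\ell+\delta)\bigr)\rho\le\rho .
\]
Together with \eqref{eq:GA}, this shows that
\[
(u,f)\mapsto\bigl(\mathsf Af,\ f-\Psi(u,f)\bigr)
\]
maps $\mathfrak U\times\mathfrak F$ to itself.

This set is convex, and it is compact in the topology of locally uniform convergence. On it, that convergence implies local convergence of $u$ in $C^3$ and of $f$ in $C^1$. The map is continuous for the following reasons. The charts, phases and cutoffs do not depend on $u$. On a compact subset of $M$, only finitely many slabs and charts are involved, and $\sigma_j$, $\hat g$, $P_\gamma$ depend continuously on $u$. The operators $G_\gamma,A_\gamma$ are conjugates of fixed bounded operators from $C^{0,\alpha}$ to $C^{2,\alpha}$ by automorphisms depending continuously on $P_\gamma$, and they are applied to tensors with fixed compact supports.

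By the Schauder--Tychonoff theorem there is a fixed point. At it, $u=\mathsf Af$ and $\Psi=0$. Since $\tilde u=u$ for $r\ge2$, we get $\Phi(\hat g,\mathsf Gf)=0$ for $r\ge2$.

Now repeat the construction starting from the level $-i$ instead of $0$, for $i=1,2,\dots$. All the estimates are independent of $i$. So a subsequence of the pairs $(\hat g,\mathsf Gf)$ converges locally in $C^3$ to a pair $(\hat g,h)$ of class $C^{3,\alpha}$, with $\Phi(\hat g,h)=0$ on all of $M$.

On every unit ball, $g=\hat g+h$ is $O(\delta)$-close in $C^{3,\alpha}$ to a left-invariant metric from a fixed compact subset of $\cP$. Hence $C^{-1}g_0\le g\le Cg_0$, and the curvature of $g$ is $O(\delta)$-close to that of $S$. In particular, $g$ is complete and $\Ric(g)\le-g$. The field $W$ is bounded, so it vanishes, and $\Ric(g)=-Qg$. \qed

\section{Applications of Theorem~\ref{th:main}}\label{s:appl}

\begin{proof}[Proof of Theorem~\ref{th:solv}]
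1. For $\n=\R^n$, the space $S$ is hyperbolic, $Q=n$ and $\la_+=1$. As $\mathring Rh=h-(\Tr h)g_S$, we have $\varrho=1$. So \eqref{eq:adm} holds for $n\ge4$.

For $\n=\n_0\oplus\R^k$ we have $\phi=\phi_0\oplus\id$. So $Q=\Tr\phi_0+k$, while $\la_+$ does not depend on $k\ge1$. The space $S$ is the warped product of the group $S_0$ of $\R e_0\oplus\n_0$ with $\R^k$, with the warping function $e^r$. As $\ric_{\n_0}=Q(\phi_0-\id)$, the structure constants of $S_0$ are $O(\sqrt Q)$, and its curvature is $O(Q)$. The remaining $O(k^2)$ nonzero curvature components of $S$ are bounded. So the norm of the curvature tensor, and hence $\varrho$, is $O(Q)$. This gives \eqref{eq:adm} for large $k$.

2. For a nearby bracket, the kernel of the form $X\mapsto\Tr\ad_X$ is an ideal of codimension one close to $\n$. After a linear change close to the identity, we can assume that it equals $\n$ as a vector space. The derivation $-\ad_{e_0}$ of this ideal is close to $\phi$, so its eigenvalues have positive real parts, and the ideal is nilpotent. Let $N'$ be its group. The simply connected group $S'$ of the new bracket is identified with $\R\times N'$ by $(r,x)\mapsto x\exp(re_0)$.

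Give $S'$ the $K$-structure generated by the left-invariant frame, with the connection in which that frame is parallel. At the identity, use the chart with $F=\exp_{N'}\circ\log_N$. At the other points, use its left translates, which have the form required by Definition~\ref{d:mod}. In these charts, the frame converges smoothly on compact sets to that of $S$ as the bracket tends to that of $\s$. So $S'$ is $\eta$-modelled on $S$ when the brackets are close enough, and Theorem~\ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2step}]
Let $\n'$ be of type $(p,q)$. Its bracket is an element $\mu\in\Lambda^2(\R^q)^*\otimes\R^p$, given by skew-symmetric matrices $J_1,\dots,J_p$. Nonsingularity means that $\det\sum z_iJ_i\ne0$ for all $z\in\R^p\setminus0$. So the set $\{z\mid|\det\sum z_iJ_i|\le1\}$ has finite volume. This volume is invariant under $\mathrm{SL}(q)\times\mathrm{SL}(p)$, and it tends to infinity as the bracket tends to zero. Therefore the closure of the orbit of $\mu$ does not contain zero.

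Let $\mu_0\ne0$ be a vector of least norm in that closure, with matrices $J_i^0$. By minimality, $\sum(J^0_i)^2$ and $(\Tr J^0_iJ^0_j)$ are nonzero scalar matrices. So the Ricci operator of $\mu_0$ is scalar on each of $\R^q$ and $\R^p$. Hence $\mu_0$ defines a nilsoliton $\n_0$, whose pre-Einstein derivation $\phi_0$ is a multiple of $\id_{\R^q}\oplus2\,\id_{\R^p}$.

Take $k$ so large that $\n_0\oplus\R^k$ is admissible. Choose brackets $\mu_j\to\mu_0$ in the orbit of $\mu$. Each of them has $\phi_0$ as a derivation. The extensions of $\mu_j\oplus\R^k$ by $\phi_0\oplus\id$ have nilradicals isomorphic to $\n'\oplus\R^k$, and they converge to the Einstein extension of $\n_0\oplus\R^k$. The claim follows from Theorem~\ref{th:solv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pinch}]
Let $n=m-1\ge4$ and $\n=\R^n$, so that $S$ is the hyperbolic space and $K=\mathrm O(n)$. Let $(M,g_1)$ be complete and simply connected, with curvature in $[-1-\epsilon,-1]$. It is enough to show that, given $\eta$, for small $\epsilon$ the metric $g_1$ is $2$-bi-Lipschitz to a metric $\eta$-modelled on $S$. All limits below are taken as $\epsilon\to0$, uniformly in $M$ and in the base point.

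We first smooth the metric. By \cite{Sh}, the Ricci flow $g(t)$ starting at $g_1$ exists with bounded curvature up to a time $t_0=t_0(n)$. At that time, each covariant derivative of the curvature is bounded in terms of $n$ and its order. Let $Z$ be the difference between the curvature tensor of $g(t)$ and the tensor of constant curvature $-(1+2nt)^{-1}$. The evolution equation of the curvature gives $\partial_t|Z|^2\le\Delta|Z|^2+C|Z|^2$, so $|Z|\le C\epsilon$.

Thus $g_2=g(t_0)/(1+2nt_0)$ is $e^{C\epsilon}$-bi-Lipschitz to $g_1$ and has curvature $-1+O(\epsilon)$. By interpolation, every covariant derivative of its curvature tends to zero. So in normal coordinates, $g_2$ converges smoothly on compact sets to the hyperbolic metric.

Let $b$ be a Busemann function of $g_2$. By \cite{HI}, $b$ is of class $C^2$, $|\nabla b|=1$, and $\nabla db=g_2-db^2+O(\epsilon)$. So $(e^b)''=(1+O(\epsilon))e^b$ along unit speed geodesics. For a unit vector $v$ at $x$ and bounded $t$, this gives
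\[
b(\exp_xtv)-b(x)=\log\bigl(\cosh t+\<v,\nabla b\>\sinh t\bigr)+o(1).
\]
The main term is a Busemann function of the hyperbolic space.

Let $r(x)$ be the average of $b\circ\exp_x$ against a fixed smooth radial probability density of compact support on $T_xM$. On the hyperbolic space, this operation changes a Busemann function by a constant. So in normal coordinates, and up to an additive constant, $r$ converges smoothly on compact sets to a hyperbolic Busemann function.

In particular, $|\nabla r|\to1$. The flow of $\nabla r/|\nabla r|^2$ is therefore complete, and it identifies $M$ with $\R\times\Sigma$, where $\Sigma=r^{-1}(0)$. Let $g_0$ be the sum of $dr^2$ and the metrics induced by $g_2$ on the level sets. Take the $\mathrm O(n)$-structure of $g_0$-orthonormal frames whose first vector is $\partial_r$. Let $\nabla^0$ be the connection induced by the Levi-Civita connection on the summands $\R\partial_r$ and $T\Sigma$. On the hyperbolic space, this is the connection in which the left-invariant frame is parallel.

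Near any point, the level set of $r$ converges smoothly to a horosphere, and the flow converges to the normal flow of that horosphere. This gives the charts of Definition~\ref{d:mod} for small $\epsilon$. Theorem~\ref{th:main} now gives an Einstein metric uniformly equivalent to $g_1$, whose curvature is as close to $-1$ as we wish.
\end{proof}

\end{document}
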